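\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bool}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\pK}{\mathsf{pK}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\prBPP}{\mathsf{prBPP}}
\newcommand{\AvgBPP}{\mathsf{AvgBPP}}
\newcommand{\HeurBPP}{\mathsf{HeurBPP}}
\newcommand{\DistNP}{\mathsf{DistNP}}
\newcommand{\PSAMP}{\mathsf{PSAMP}}
\newcommand{\SAT}{\mathsf{SAT}}
\newcommand{\MINKT}{\mathsf{MINKT}}
\newcommand{\MINpKT}{\mathsf{MINpKT}}
\newcommand{\GapMINpKT}{\mathsf{Gap}\textnormal{-}\mathsf{MINpKT}}
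\newcommand{\poly}{\mathsf{poly}}
\newcommand{\dist}{\mathrm{dist}}

\title{Time-Bounded Kolmogorov Complexity Is NP-Complete\\ for Multitape Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The question of whether $\MINKT$, the problem of computing time-bounded Kolmogorov complexity, is $\NP$-hard goes back to Ko~\cite{Ko91}. Hardness is known for conditional, partial, nondeterministic and oracle variants. Goldberg, Hu, Lu, Lyu, and Oliveira~\cite{GHLLO26} recently used an oracle variant to express the worst-case versus average-case question for the polynomial hierarchy in terms of meta-complexity.

We prove, unconditionally, that $\MINKT$ itself is $\NP$-complete under randomized many-one reductions, in the multitape model of their work with the usual encoding of machines by transition tables. The hard instances have time bounds close to the length $n$ of the string. It is $\NP$-hard to distinguish strings that can be compressed by $n^{\Omega(1)}$ bits with decoding time $n+\sqrt n$ from strings that can be compressed by only $O(1)$ bits with decoding time $n+n/\log^2 n$. If the number of tapes is a large enough constant, the second time bound improves to $(1+\varepsilon)n$.

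It follows that $\MINKT\in\coNP$ if and only if $\NP=\coNP$, and that excluding Heuristica for $\NP$ is equivalent to a worst-case to average-case connection for $\MINKT$. The proof reduces from the minimum distance problem for linear codes. Its main step shows that a program which prints a nearly random string at nearly full speed behaves like an adversary with bounded storage.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The time-bounded Kolmogorov complexity $\K^t(x)$ is the size of a smallest program that prints $x$ within $t$ steps. The language $\MINKT$ consists of the triples $(x,1^s,1^t)$ with $\K^t(x)\le s$. It belongs to $\NP$, and its $\NP$-hardness is a longstanding open problem~\cite{Ko91,HLO26}.

Much of the interest in this problem comes from average-case complexity. To exclude Heuristica~\cite{Imp95} is to prove
\begin{equation}\label{eq:heuristica}
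\DistNP\subseteq\AvgBPP\quad\Longrightarrow\quad\NP\subseteq\BPP .
\end{equation}
Hirahara~\cite{Hir18} showed that average-case algorithms for $\NP$ give worst-case algorithms for a gap version of $\MINKT$. Consequently, $\NP$-hardness with a large enough gap would exclude Heuristica. Liu and Pass~\cite{LP20} characterized one-way functions by the average-case hardness of $\K^t$, which suggests a similar route to cryptography. Both routes begin with an $\NP$-hardness theorem.

Goldberg, Hu, Lu, Lyu, and Oliveira~\cite{GHLLO26} made the first route exact for the polynomial hierarchy. They proved that the analogue of \eqref{eq:heuristica} for $\PH$ is equivalent to a \emph{gap reduction} for probabilistic Kolmogorov complexity with $\PH$ oracles: algorithms that tolerate a time gap of $t$ versus $\poly(t)$ should yield algorithms for the gap $t$ versus $t+\poly(n)$. The worst-case half of their proof shows that the second task captures $\NP$. It needs the programs to have a $\SAT$ oracle, and with that oracle the compression problem is no longer known to lie in $\NP$. This leaves the following question.
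\begin{center}
\emph{Does time-bounded Kolmogorov complexity capture the hardness of $\NP$ without an oracle?}
\end{center}
We show that it does, in their machine model and by a many-one reduction.

\subsection{Results}

As in~\cite{GHLLO26}, a program is a multitape Turing machine together with an advice string, and time counts the steps of that machine. Section~\ref{sec:model} states the conventions in full.

\paragraph{NP-Completeness.} The main result is the following.

\begin{theorem}[Main Theorem]\label{thm:main}
There are a constant $\beta>0$ and a randomized polynomial-time algorithm that maps a Boolean formula $\varphi$ to a string $x$, whose length $n$ depends only on $\varphi$, such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $\K^{n+\sqrt n}(x)\le n-n^\beta$ with probability $1$.
\item If $\varphi$ is unsatisfiable, then for every integer $\Delta\ge0$,
\[
\Pr\bigl[\K^{n+n/\log^2n}(x)\le n-\Delta\bigr]\le 2^{1-\Delta}+2^{-n^\beta}.
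\]
\end{enumerate}
Moreover, $\MINKT$ is $\NP$-complete, and its probabilistic version $\MINpKT$ is $\NP$-hard, under randomized many-one reductions with one-sided error.
\end{theorem}

Up to its last term, the inequality in Item~2 is the counting bound for a uniformly random string. The theorem also shows that computing $\K^{t(n)}$ is $\NP$-hard for each fixed time bound $t(n)$ between $n+\sqrt n$ and $n+n/\log^2n$. When the number of tapes is fixed, the time gap becomes multiplicative.

\begin{theorem}[Fixed Number of Tapes]\label{thm:fixed}
There is a constant $r_0$ such that for every $r\ge r_0$ there is $\varepsilon>0$ with the following property. If programs may use at most $r$ tapes, then Theorem~\ref{thm:main} holds with $(1+\varepsilon)n$ in place of $n+n/\log^2n$.
\end{theorem}

Since the error is one-sided, we also learn exactly when time-bounded incompressibility has short proofs.

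\begin{corollary}\label{cor:worst}
We have $\MINKT\in\BPP\iff\MINpKT\in\prBPP\iff\NP\subseteq\BPP$. Also, $\MINKT\in\coNP\iff\NP=\coNP$.
\end{corollary}

\paragraph{Heuristica for NP as Meta-Complexity.} A many-one reduction transfers average-case hardness as well. Hence a single oracle-free problem captures both sides of \eqref{eq:heuristica}.

\begin{theorem}[Heuristica and $\MINKT$]\label{thm:avg}
We have $(\MINKT,\PSAMP)\subseteq\AvgBPP$ if and only if $\DistNP\subseteq\AvgBPP$, and likewise for $\HeurBPP$. Furthermore, Items~1 and~2 below are equivalent, and Item~3 implies both.
\begin{enumerate}
\item \emph{(Exclusion of Heuristica).} $\DistNP\subseteq\AvgBPP\implies\NP\subseteq\BPP$.
\item \emph{(Worst Case from Average Case).} $(\MINKT,\PSAMP)\subseteq\AvgBPP\implies\MINKT\in\BPP$.
\item \emph{(Oracle-Free Gap Reduction).} $\GapMINpKT\in\prBPP\implies\MINpKT\in\prBPP$.
\end{enumerate}
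\end{theorem}

\paragraph{Scope.} These results do not exclude Heuristica. Our time gap is smaller than the gap $t+\poly(n)$ that~\cite{GHLLO26} obtain with a $\SAT$ oracle, and much smaller than $\poly(t)$. The proof also depends on the machine model. We make no claim about a fixed superlinear bound such as $t(n)=n^2$, about random-access machines, or about definitions of $\K^t$ that count the steps of an arbitrary universal machine.

\subsection{Techniques}

\paragraph{The Reduction.} We start with a binary linear code of length $N$ that either has a nonzero word of weight at most $d$, or has distance at least $\gamma d$ for a large constant $\gamma$. The reduction outputs a string
\[
x=F\circ R\circ P\circ Y .
\]
Here $F$ is a long random \emph{table} with one row for each coordinate of the code, $R$ is a list of random \emph{pointers} into the table, and $P$ is random \emph{padding}. The short suffix $Y$ consists of parities of the table bits selected by $R$. These parities are chosen according to the code. A word of weight $d$ yields $m=n^{\Omega(1)}$ independent parities of $Y$ that involve only $d$ rows of $F$. If the distance is $\gamma d$, then every nontrivial parity of $Y$ involves at least $\gamma d$ rows.

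Given a word of small weight, a program copies $F$, $R$ and $P$ from its advice to its output, one bit per step. It saves the $d$ relevant rows as they go by, and processes them while it is copying $P$. It can then leave $m$ bits of $Y$ out of its advice.

\paragraph{Printing at Full Speed Means Bounded Storage.} The difficulty is the lower bound. The string $x$ has the same redundancy in both cases, and the advice may be an arbitrary encoding of $x$. We must show that no fast program can exploit this redundancy when the distance is large.

Suppose that a program prints $x$ in $n+\tau$ steps. By time $|F|+\tau$ it has printed $F$, and it has read at most $|F|+\tau$ bits of advice. Since $F$ is random, only about $\tau$ of these bits can concern the pointers. So the program must prepare its tapes while knowing very little about $R$. In the remaining $n-|F|$ steps it can reach only the cells near its heads, and these hold much less information than $\gamma d$ rows. It is therefore in the position of an eavesdropper in Maurer's bounded-storage model~\cite{Mau92}. We show that $Y$ looks uniform to such an eavesdropper, with an error small enough to absorb a union bound over the $\tau$ bits of lookahead.

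\paragraph{Tapes and Finite Control.} The machine is part of the program, which creates two further problems. First, it could keep the pointers in its transition table, where they are available from the start. This does not pay, because transition tables are a redundant way to encode data. Second, it could use logarithmically many tapes and so reach more cells. We let the honest program use logarithmically many tapes too. A constant gap $\gamma$ then suffices, and the reduction runs in polynomial time.

\subsection{Related Work}

The closest results are those of Hu, Lu, and Oliveira~\cite{HLO26} and of Goldberg et al.~\cite{GHLLO26}. They derive $\NP\subseteq\BPP$ from efficient algorithms for nondeterministic and for $\SAT$-oracle Kolmogorov complexity, respectively. Randomized $\NP$-hardness reductions are known for conditional complexity when the time bound is smaller than the length of the condition~\cite{LP22,Hir22a}, and for partial strings~\cite{Hir22b}. Huang, Ilango, and Ren~\cite{HIR23} treat conditional complexity with large time bounds under a cryptographic assumption. Ilango~\cite{Ila23} proves hardness when programs have access to a random oracle. Hirahara and Ilango~\cite{HI25} obtain conditional hardness for circuit minimization.

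Ko~\cite{Ko91} gave a relativization barrier to the $\NP$-hardness of $\MINKT$. Our proof avoids it by starting from an inapproximability theorem for the minimum distance problem~\cite{DMS03,AK14}, which rests on the PCP theorem. Saks and Santhanam~\cite{SS22} give evidence against reductions whose running time is much smaller than $t$. Our reduction is not of this kind, since $t$ is about the length of its output.

Several ingredients are classical. Bounding a fast Turing machine by the information near its heads goes back to Rabin~\cite{Rab63} and Hennie~\cite{Hen66}, and Paul, Seiferas, and Simon~\cite{PSS81} combined this method with incompressibility. In those works the input arrives online by definition, whereas here online behavior must be forced on an arbitrary description. Extracting parities of randomly selected table bits is standard in the bounded-storage model~\cite{Mau92,ADR02,DM04,Vad04}, and our analysis follows the proof of the leftover hash lemma~\cite{ILL89}. A codeword of small weight also serves as a computational shortcut in the witness encryption scheme of Barta, Ishai, Ostrovsky, and Wu~\cite{BIOW20}.

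\section{Preliminaries}

Logarithms are in base $2$, concatenation is written $\circ$, and $[k]=\{1,\dots,k\}$. We identify bits with elements of $\F_2$.

\subsection{Computational Model}\label{sec:model}

Following~\cite[Section~2.1]{GHLLO26}, we use multitape Turing machines over $\{0,1,\bot\}$. Each tape has one head, which starts on cell $1$ and moves at most one cell per step. A \emph{program} $\Pi=(M,\alpha)$ consists of a machine $M$ and a string $\alpha\in\bool^*$, which is placed on the input tape of $M$. Its running time is the number of steps of $M$. The description of $\Pi$ lists the encoding $\langle M\rangle$ and the string $\alpha$, each preceded by its length in self-delimiting form. Its size $|\Pi|$ is thus $|\langle M\rangle|+|\alpha|$ plus a logarithmic term that depends only on these two lengths.

The output is read from a designated, initially blank tape, from cell $1$ up to the first blank. Our lower bound allows all tapes to be two-way and writable. Our upper bound uses the input and output tapes in one direction only.

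The model of~\cite{GHLLO26} calls for a standard encoding of machines. We use two properties of it.
\begin{description}
\item[(E1)] If $M$ has $q$ states and $r$ tapes, then $\max\{q,2^r\}\le|\langle M\rangle|\le(q2^r)^{O(1)}$.
\item[(E2)] For large $L$, at most $2^{L-\sqrt L}$ strings of length $L$ are encodings of machines.
\end{description}
Both hold for the usual encoding, which gives $q$ and $r$ and then lists the $q3^r$ entries of the transition table, with two bits for each symbol and each head move. Indeed, an encoding of length $L$ has $\Omega(L/\log L)$ entries, and each entry has a two-bit field with only three legal values.

A second model in~\cite{GHLLO26} allows a program to be a sequence of pairs $(M_i,\alpha_i)$, run one after another. Our results hold for it too, as explained at the end of Section~\ref{sec:hard}.

\subsection{Kolmogorov Complexity and Meta-Complexity}

\begin{definition}
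Let $\K^t(x;\omega)$ be the least size of a program that outputs $x$ within $t$ steps when its randomness tape holds $\omega$. We write $\K^t(x)$ when $\omega$ is empty. Let $\pK^t_\lambda(x)$ be the least $s$ with $\Pr_{\omega\sim\bool^t}[\K^t(x;\omega)\le s]\ge\lambda$.
\end{definition}

The promise problem $\MINpKT$ has inputs $(x,1^s,1^t,1^j,1^i)$. It asks to distinguish $\pK^t_{i/j}(x)\le s$ from $\pK^t_{(i-1)/j}(x)>s$. For a polynomial $p$, its gap version has the no-condition $\pK^{t'}_{(i-1)/j}(x)\ge s+\log t'$, where $t'=p(t+i+j)$. We write $\GapMINpKT\in\prBPP$ if the gap version is in $\prBPP$ for some $p$.

\subsection{Useful Tools}

For a matrix $G\in\F_2^{h\times N}$ of rank $h$, let $\dist(G)$ be the least weight of a nonzero vector in its row space.

\begin{theorem}[Following \cite{AK14}]\label{thm:mdp}
For every $\gamma>1$ there is $\kappa>0$ such that the following promise problem is $\NP$-hard under deterministic many-one reductions. Given $G\in\F_2^{h\times N}$ of rank $h$ and an integer $d$ with $\kappa N\le d\le N$, distinguish $\dist(G)\le d$ from $\dist(G)\ge\gamma d$. One may assume that $N$ is a power of two larger than any prescribed constant.
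\end{theorem}

\begin{proof}
Austrin and Khot~\cite[Theorem~1.1 and Section~3.2]{AK14} prove this for some constant $\gamma_0>1$, with $d$ a constant fraction of the length. Length and distance are both multiplicative under tensor products, so a constant tensor power gives the gap $\gamma$. Repeating all coordinates makes $N$ large. Adding zero coordinates makes it a power of two and costs at most a factor of two in $\kappa$.
\end{proof}

\begin{lemma}[An Explicit Code \cite{AGHP92}]\label{lem:inner}
Fix an integer $a\ge1$. For a power of two $N\ge2$, let $m=N^a$ and $\mu=N^{2a+2}$. There is a matrix $H\in\F_2^{m\times\mu}$ of rank $m$, computable in time $\poly(\mu)$, with $\dist(H)\ge\mu/4$.
\end{lemma}

\begin{proof}
Index the columns by pairs $(\xi,\eta)$ of elements of the field of size $mN$, viewed as bit vectors. Let $H[i,(\xi,\eta)]$ be the inner product of $\xi^{i-1}$ and $\eta$. For nonzero $v\in\F_2^m$, the polynomial $\sum_iv_i\xi^{i-1}$ is nonzero for at least half of all $\xi$. For each such $\xi$, half of all $\eta$ give a nonzero entry of $v^{\mathsf T}H$.
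\end{proof}

\begin{lemma}[Real-Time Clocks]\label{lem:clock}
Fix $e\ge1$. After a preparation phase with $O(N)$ steps and states, a machine with $e$ extra tapes and $O(1)$ extra bits of state can count events without delay, at most one per step. It can tell at each moment, for each $i\le e$, whether the count is divisible by $N^i$.
\end{lemma}

\begin{proof}
Write $10^{N-1}1$ on each tape, and let its head travel back and forth between the two ones, starting on a one. At an event, move head $i$ by one cell exactly when heads $1,\dots,i-1$ all scan a one. By induction on $i$, after $k$ events head $i$ has moved $\lceil k/N^{i-1}\rceil$ times, and heads $1,\dots,i$ all scan a one if and only if $N^i$ divides $k$.
\end{proof}

\subsection{Average-Case Complexity}

Let $\PSAMP$ be the class of polynomial-time samplable families $\mathcal D=\{\mathcal D_n\}$. The class $\DistNP$ consists of the pairs $(L,\mathcal D)$ with $L\in\NP$ and $\mathcal D\in\PSAMP$. We write $(L,\PSAMP)$ for the set of all pairs $(L,\mathcal D)$ with $\mathcal D\in\PSAMP$.

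We use the constants of~\cite{GHLLO26}. Let $\mathcal A(w,1^n,1^k)$ be a randomized polynomial-time algorithm. It places $(L,\mathcal D)$ in $\HeurBPP$ if, outside a set of $w$ of $\mathcal D_n$-probability at most $1/k$, it outputs $L(w)$ with probability more than $3/5$. It places $(L,\mathcal D)$ in $\AvgBPP$ if two conditions hold. On every $w$ in the support, it outputs $L(w)$ or $\bot$ with probability at least $4/5$. Outside a set of $w$ of probability at most $1/k$, it outputs $\bot$ with probability less than $1/5$.

The next result is used only for Item~3 of Theorem~\ref{thm:avg}.

\begin{theorem}[{\cite[Section~3.2]{GHLLO26}, following \cite{Hir18,GKLO22,HLO26}}]\label{thm:wa}
If $(\MINKT,\PSAMP)\subseteq\AvgBPP$, then $\GapMINpKT\in\prBPP$.
\end{theorem}

\section{Proof of the NP-Completeness Theorem}

We prove Theorems~\ref{thm:main} and~\ref{thm:fixed} together. Let $r$ be the number of tapes that programs may use, so that $r=\infty$ corresponds to Theorem~\ref{thm:main}.

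\subsection{The Reduction}

\paragraph{Parameters.} Integers $a\ge2$, $b\ge3$ and $r_0$, which depend only on the encoding of machines, are fixed in Section~\ref{sec:easy}. Assume $r\ge r_0$. Put $\theta=r$ if $r$ is finite, and $\theta=4a+8$ otherwise. Apply Theorem~\ref{thm:mdp} with $\gamma=10^4\theta$ to obtain $\kappa$, and let $(G,d)$ be an instance. Throughout, $N$ is sufficiently large in terms of all these constants.

Let $\rho=1$ if $r$ is finite. Otherwise let $\rho$ be the largest power of two that is at most $\log N$. Let $B\ge4$ be the least power of two with $B/\log B\ge\rho/\kappa$. Then $\rho$ divides $B$, and $B=O(\rho\log(2\rho))$. Set
\[
m=N^a,\qquad \mu=N^{2a+2},\qquad Q=N^b,\qquad A=\mu Q,\qquad V=dAB,\qquad \tau=dA/8 .
\]
A row of the table will have $A$ blocks of $B$ bits, so $V$ is the size of $d$ rows. From $\kappa N\le d\le N$ and the choice of $B$ we get
\begin{equation}\label{eq:params}
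NA\le V,\qquad dA\le V/\rho,\qquad NA\log B\le V/\rho,\qquad \log B\le B/\rho .
\end{equation}

\paragraph{The String.} Let $H$ be the matrix from Lemma~\ref{lem:inner}, and order $I=[N]\times[\mu]\times[Q]$ lexicographically. Choose independently and uniformly
\[
F=(F_i)_{i\in I}\in(\bool^B)^I,\qquad R=(R_i)_{i\in I}\in[B]^I,\qquad P\in\bool^{10V/\rho}.
\]
The indices $(j,\cdot,\cdot)$ form \emph{row} $j$. Define $U\in\F_2^{N\times\mu}$ and $Y=Y_F(R)\in\F_2^{h\times m}$ by
\[
U[j,\ell]=\sum_{p\in[Q]}F_{j,\ell,p}[R_{j,\ell,p}],\qquad Y=GUH^{\mathsf T}.
\]
The output is $x=F\circ R\circ P\circ Y$. Each pointer is written with $\log B$ bits, and $Y$ is written column by column. Let $n=|x|$, and let $W=n-|F|$ be the length of the part after the table. Since $hm\le N^{a+1}\le A$, the inequalities \eqref{eq:params} give
\begin{equation}\label{eq:lengths}
10dA\le W\le12V/\rho,\qquad NA\le n\le13NAB .
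\end{equation}

The theorems follow from the next two lemmas, which are proved in Sections~\ref{sec:easy} and~\ref{sec:hard}.

\begin{lemma}[Completeness]\label{lem:yes}
If $\dist(G)\le d$, then every output $x$ of the reduction is printed within $n+\sqrt n$ steps by a program of size at most $n-m/2$ that ignores its randomness.
\end{lemma}

\begin{lemma}[Soundness]\label{lem:no}
If $\dist(G)\ge\gamma d$, then for every string $\omega$ and every $s\le n$,
\[
\Pr_x\bigl[\K^{n+\tau}(x;\omega)\le s\bigr]\le2^{s+1-n}+2^{-N}.
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:fixed}]
Map $\varphi$ to $(G,d)$ by Theorem~\ref{thm:mdp}, and sample $x$. This takes polynomial time. By \eqref{eq:lengths} we have $n\le N^{2a+b+4}$, so $\beta=1/(2a+b+4)$ satisfies $n^\beta\le N\le m/2$. Also,
\[
\tau\ge\frac{\kappa NA}{8}\ge\frac{\kappa n}{104B}.
\]
If $r$ is finite, then $B$ is a constant and $\tau\ge\varepsilon n$ for a constant $\varepsilon>0$. Otherwise $B=O(\log N\log\log N)$, and $\tau\ge n/\log^2n$. Items~1 and~2 now follow from the two lemmas.

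Take $s=n-\lfloor n^\beta\rfloor$ and $t=n+\lceil\sqrt n\rceil$. The map $\varphi\mapsto(x,1^s,1^t)$ reduces $\SAT$ to $\MINKT$. It never errs on satisfiable formulas, and errs with probability at most $5\cdot2^{-n^\beta}$ on the others. For $\MINpKT$, use the thresholds $2/3$ and $1/3$. Lemma~\ref{lem:no} holds for each $\omega$, so Markov's inequality gives $\Pr_x[\pK^t_{1/3}(x)\le s]\le15\cdot2^{-n^\beta}$ in the unsatisfiable case. Both errors are below $1/100$ because $N$ is large.
\end{proof}

\subsection{The Easy Direction}\label{sec:easy}

\begin{proof}[Proof of Lemma~\ref{lem:yes}]
Choose a nonzero $v\in\F_2^h$ such that $c=v^{\mathsf T}G$ has weight at most $d$. The vector
\[
z=v^{\mathsf T}Y=(cU)H^{\mathsf T}\in\F_2^m
\]
depends only on the rows $j$ with $c_j=1$, which we call \emph{active}. Let $i^*$ be the last index with $v_{i^*}=1$, and let $Y^-$ be $Y$ without row $i^*$. The advice is $\alpha=F\circ R\circ P\circ Y^-$, of length $n-m$.

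The machine $M$ has $c$ and $v$ built into its transition table. It first prepares two clocks as in Lemma~\ref{lem:clock}, one for counting output bits and one for counting blocks. It then proceeds in four stages.
\begin{enumerate}
\item It copies $F$ to the output, one bit per step. It also distributes the bits of the active rows cyclically among $\rho$ storage tapes. A block occupies $B/\rho$ cells on each of them.
\item It copies $R$ to the output, one bit per step. It also saves the pointers of the active rows on one further tape.
\item It copies $P$ to the output, one bit per step. In parallel it computes $z$, as described below.
\item It prints $Y$ in $O(hm)$ steps. In column $\ell$, it supplies the missing entry $Y[i^*,\ell]=z_\ell+\sum_{i<i^*}v_iY[i,\ell]$.
\end{enumerate}
A row of $F$, a row of $R$, and $P$ have lengths $BA$, $(\log B)A$, and $(10dB/\rho)A$. Each is $A$ times an integer that is at most $N^2$, and $A$ is a fixed power of $N$. So the first clock and a few counters in the finite control detect all boundaries in Stages~1--3.

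To compute $z$, the machine first rewinds the storage tapes and the pointer tape simultaneously. This takes at most $V/\rho+O(1)$ steps. For each of the at most $dA$ saved blocks, it reads the pointer into its finite control and then sweeps the block with all $\rho$ heads, picking up the selected bit. This takes $\log B+B/\rho\le2B/\rho$ steps per block, and at most $2V/\rho$ steps in all. Using the second clock, it sums each group of $Q$ selected bits and adds the result to the appropriate cell of an accumulator of length $\mu$. Maintaining the accumulator costs $O(d\mu)$ further steps, and at the end it holds $cU$. Finally, a fixed subroutine multiplies by $H^{\mathsf T}$ in time $\poly(\mu)$. Given $a$, we choose $b$ so that this time is at most $A$. By \eqref{eq:params}, the whole computation takes at most $5V/\rho<|P|$ steps, so it ends during Stage~3.

The total running time is $n+O(N+hm)$. This is at most $n+\sqrt n$, since $hm\le N^{a+1}$ and $n\ge NA\ge N^{2a+6}$.

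It remains to bound the size. The machine has $\rho+r_1$ tapes, where $r_1$ depends only on $a$ and $b$. Its state consists of an absolute constant number of registers, each with at most $N^2$ values, and of a component whose size depends only on $a$ and $b$. Since $2^\rho\le N$, property (E1) gives $|\langle M\rangle|=O(N^C)$ for an integer $C\ge1$ that depends only on the encoding. We fix $a=C+1$, then $b$ as above, and then $r_0=r_1+1$. The machine respects the bound $r$ on the number of tapes, and
\[
|\Pi|\le n-m+O(N^{a-1})+O(\log n)\le n-m/2. \qedhere
\]
\end{proof}

\subsection{The Hard Direction}\label{sec:hard}

In this subsection we assume $\dist(G)\ge\gamma d$. Put
\[
\sigma=\gamma V/128,\qquad \delta=2^{-dA/2}.
\]

\subsubsection{Technical Tools}

The first lemma says that a fixed test distinguishes the part after the table from a uniform string for very few tables.

\begin{lemma}[Extraction]\label{lem:ext}
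For every $S\subseteq\bool^W$, less than a $2^{-\sigma}$ fraction of the tables $F$ satisfy
\begin{equation}\label{eq:bad}
\Pr_{R,P}\bigl[R\circ P\circ Y_F(R)\in S\bigr]>|S|\,2^{-W}+\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of these tables, and suppose that its density is at least $2^{-\sigma}$. Put $D=\gamma dA/4$. Since $\gamma d\le N$, we have $D\le NA$.

We first show that every nontrivial parity of $Y$ involves at least $D$ blocks. For a nonzero $\Xi\in\F_2^{h\times m}$, the entrywise inner product satisfies $\langle\Xi,Y\rangle=\langle G^{\mathsf T}\Xi H,U\rangle$. The matrix $G^{\mathsf T}\Xi H$ is nonzero, because $G$ and $H$ have full row rank. Its columns lie in the row space of $G$, so it has at least $\gamma d$ nonzero rows. Each of these lies in the row space of $H$ and has weight at least $\mu/4$. Each entry of $U$ involves $Q$ blocks of its own. Hence there is a set $I_\Xi\subseteq I$ of size at least $D$ such that, for all tables $E$ and all $R$,
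\begin{equation}\label{eq:parity}
\langle\Xi,Y_E(R)\rangle=\sum_{i\in I_\Xi}E_i[R_i].
\end{equation}

Call a block $E_i$ \emph{skewed} if $\bigl|\frac1B\sum_{k\in[B]}(-1)^{E_i[k]}\bigr|>1/2$. Call $E$ \emph{degenerate} if it has at least $D/2$ skewed blocks. By Hoeffding's inequality, a uniform block is skewed with probability at most $2e^{-B/8}$. Using $NA\le V$, a uniform table is therefore degenerate with probability at most
\[
2^{NA}\bigl(2e^{-B/8}\bigr)^{D/2}\le2^{2NA-BD/16}\le2^{2V-\gamma V/64}.
\]
Let $F,F'$ be independent and uniform in $\mathcal F$. For each value of $F$, restricting $F'$ to $\mathcal F$ increases probabilities by a factor of at most $2^\sigma$. Thus
\[
\Pr[F+F'\text{ is degenerate}]\le2^{2V-\gamma V/128}\le2^{-2V}\le2^{-2dA}.
\]
If $E$ is not degenerate, then at least $D/2$ of the blocks in $I_\Xi$ are not skewed. The pointers are independent, so \eqref{eq:parity} gives
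\[
\bigl|\mathbb E_R\,(-1)^{\langle\Xi,Y_E(R)\rangle}\bigr|\le2^{-D/2}\le2^{-2dA}.
\]
For fixed $R$, the map $E\mapsto Y_E(R)$ is linear. Summing over all $\Xi$ and using $hm+1\le dA$, we obtain
\[
2^{hm}\Pr_{F,F',R}\bigl[Y_F(R)=Y_{F'}(R)\bigr]
=\sum_{\Xi}\mathbb E\,(-1)^{\langle\Xi,Y_{F+F'}(R)\rangle}
\le1+2^{hm+1-2dA}\le1+\delta^2 .
\]
Let $p_R$ be the distribution of $Y_F(R)$ for uniform $F\in\mathcal F$. By the Cauchy--Schwarz inequality,
\[
\mathbb E_R\sum_y\bigl|p_R(y)-2^{-hm}\bigr|
\le\Bigl(2^{hm}\,\mathbb E_R\sum_yp_R(y)^2-1\Bigr)^{1/2}\le\delta .
\]
Since $P$ is uniform and independent, $R\circ P\circ Y_F(R)$ is within statistical distance $\delta/2$ of uniform. This contradicts the average of \eqref{eq:bad} over $\mathcal F$.
\end{proof}

Next we rule out programs that hide much information in their finite control. Let $L_0=N^{2a+4}$, so that $L_0\le A/N$. Call a program \emph{light} if its machine has an encoding of length at most $L_0$, and \emph{heavy} otherwise.

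\begin{lemma}[Heavy Programs]\label{lem:heavy}
Fix $\omega$. With probability at least $1-2^{-2N}$, no heavy program of size at most $n$ outputs $x$. Moreover, every light program has at most $\theta\rho$ tapes.
\end{lemma}

\begin{proof}
A description of size at most $n$ with $|\langle M\rangle|=L$ is determined by $\langle M\rangle$, its position in the description, and the remaining bits. By (E2), there are at most $n\cdot2^{L-\sqrt L}\cdot2^{n-L+1}$ such descriptions. The first $n-hm$ bits of $x$ are uniform, so any fixed string equals $x$ with probability at most $2^{hm-n}$. A union bound over $L_0<L\le n$ gives probability at most
\[
n^2\,2^{1+hm-N^{a+2}}\le2^{-2N}.
\]
The second assertion is immediate when $r$ is finite. Otherwise, (E1) bounds the number of tapes by $\log L_0=(2a+4)\log N\le(4a+8)\rho$.
\end{proof}

We will cut each computation at time $T=|F|+\tau$. Note that $T<n$ by \eqref{eq:lengths}, and that $(n+\tau)-T=W$.

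\begin{lemma}[The Table Is Printed Early]\label{lem:early}
Suppose that a program outputs a string of length $n$ within $n+\tau$ steps. Then output cells $1,\dots,|F|$ hold their final contents after $T$ steps.
\end{lemma}

\begin{proof}
Suppose that the output head is on one of these cells after $T$ or more steps. It is then at distance at least $W$ from cell $n$, which must be written at some point. If cell $n$ is written later, the computation takes at least $T+W+1$ steps. If it was written earlier, the computation takes at least $(n-1)+W$ steps. Both numbers exceed $n+\tau$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:no}}

Fix $\omega$ and $s\le n$. Below we consider only light programs of size at most $s$. A machine that has halted is regarded as idle.

\paragraph{Stems.} For a program $(M,\alpha)$, write $\alpha=\alpha_1\circ\alpha_2$ with $|\alpha_1|=\min\{T,|\alpha|\}$. Its \emph{stem} is $\pi=(M,\alpha_1,k)$, where $k=k(\pi)=|\alpha_2|$. The $2^k$ programs with a given stem have the same size. Therefore
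\begin{equation}\label{eq:stems}
\sum_\pi2^{k(\pi)}\le2^{s+1},\qquad \#\{\text{stems}\}\le(n+1)\,2^{L_0+T+2}.
\end{equation}
In its first $T$ steps a machine reads no input cell beyond cell $T$. So these steps are determined by the stem. Let $F(\pi)$ be the contents of output cells $1,\dots,|F|$ at time $T$.

\paragraph{Snapshots.} The \emph{snapshot} $Z(\pi)$ consists of $M$, $k$, and the following data at time $T$:
\begin{itemize}
\item the state and the positions of all heads;
\item the contents of all cells within distance $W$ of the head of their tape, where the unread input cells $T+1,\dots,T+k$ are recorded as blanks;
\item the contents of output cells $|F|+1,\dots,n$.
\end{itemize}
From a snapshot $Z$ and a string $\alpha_2\in\bool^k$ one can simulate the next $W$ steps, and read off the resulting contents of output cells $|F|+1,\dots,n$. Let $S(Z)\subseteq\bool^W$ be the set of binary strings obtained in this way as $\alpha_2$ varies. Then $|S(Z)|\le2^k$. By Lemma~\ref{lem:early}, if a program with stem $\pi$ outputs $x$ within $n+\tau$ steps, then
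\begin{equation}\label{eq:event}
F=F(\pi)\qquad\text{and}\qquad R\circ P\circ Y_F(R)\in S(Z(\pi)).
\end{equation}

There are few snapshots. By Lemma~\ref{lem:heavy} and (E1), their number is at most
\[
2^{L_0+1}\,(n+1)\,L_0\,(2n+1)^{\theta\rho}\,3^{\theta\rho(2W+1)+W}\le2^{6\theta\rho W}\le2^{72\theta V}.
\]
Here we used $L_0+\log n=o(W)$ and \eqref{eq:lengths}. Call a table \emph{good} if it satisfies \eqref{eq:bad} for none of the sets $S(Z)$. Since $\sigma\ge78\theta V$, Lemma~\ref{lem:ext} and a union bound show that $F$ is good with probability at least $1-2^{-V}$.

\paragraph{Putting It All Together.} Fix a stem $\pi$. The event $F=F(\pi)$ has probability at most $2^{-|F|}$ and is independent of $(R,P)$. Hence the probability that $F$ is good and \eqref{eq:event} holds is at most
\[
2^{-|F|}\bigl(2^{k(\pi)-W}+\delta\bigr).
\]
We sum over all stems using \eqref{eq:stems}, and add the probabilities of a heavy program and of a table that is not good. This yields
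\[
\Pr\bigl[\K^{n+\tau}(x;\omega)\le s\bigr]\le2^{s+1-n}+(n+1)\,2^{L_0+\tau+2}\,\delta+2^{-2N}+2^{-V}.
\]
Recall that $\tau=dA/8$ and $\delta=2^{-dA/2}$, while $L_0+\log n=o(dA)$. So the second term is at most $2^{-dA/8}$, and the last three terms add up to at most $2^{-N}$. This proves Lemma~\ref{lem:no}.\qed

\paragraph{Sequences of Machines.} In the second model of~\cite{GHLLO26}, each machine receives the output of its predecessor on an auxiliary tape. Its randomness is shifted by the time used so far, and running times add. Completeness is unaffected. For soundness, we apply the argument above to the last pair $(M,\alpha)$ of the sequence.

That machine runs for at least $n$ steps, so the earlier machines run for at most $\tau$ steps in total. They influence it only through a string of length at most $\tau$ and a shift of at most $\tau$. Include both in the stem. Each stem still accounts for at least $2^k$ programs of size at most $s$, so the first bound in \eqref{eq:stems} is unchanged. The second grows by a factor of at most $(\tau+1)2^{\tau+1}$. The corresponding error term becomes $2^{-dA/4+o(dA)}$, which is still at most $2^{-dA/8}$. The proof of Lemma~\ref{lem:heavy} and the count of snapshots apply as written.

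\section{Consequences for Worst-Case and Average-Case Complexity}

\begin{proof}[Proof of Corollary~\ref{cor:worst}]
By Theorem~\ref{thm:main}, an efficient randomized algorithm for $\MINKT$ or $\MINpKT$ gives one for $\SAT$. Conversely, $\MINKT$ is in $\NP$, and $\MINpKT$ can be solved by sampling polynomially many strings $\omega$ and asking one $\NP$ question for each. So both are easy if $\NP\subseteq\BPP$.

Suppose that $\MINKT\in\coNP$. To prove that $\varphi$ is unsatisfiable, give a choice of coins for the reduction, together with a certificate that the resulting triple is not in $\MINKT$. Such a proof exists for every unsatisfiable formula. None exists for a satisfiable formula, because the reduction never errs on it. Hence $\NP=\coNP$. The converse holds since $\MINKT\in\NP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:avg}]
One direction of the first assertion holds because $\MINKT\in\NP$. For the other, let $(L,\mathcal D)\in\DistNP$. By Theorem~\ref{thm:main}, there is a randomized reduction $f$ from $L$ to $\MINKT$ with error at most $1/100$. The family $f(\mathcal D)$ is polynomial-time samplable. Let $\mathcal A$ be a heuristic scheme for $(\MINKT,f(\mathcal D))$, of either kind, run with failure parameter $100k$.

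Call an instance \emph{easy} if $\mathcal A$ answers it correctly with probability more than $3/5$. Under either definition, an instance drawn from $f(\mathcal D_n)$ is easy with probability at least $1-1/(100k)$. On input $w$, we sample $f(w)$ once and run $\mathcal A$ on it a large constant number of times. We output a bit if a strict majority of the runs return that bit, and we output $\bot$ otherwise.

By Markov's inequality, outside a set of $w$ of probability at most $1/k$, the instance $f(w)$ is easy with probability at least $99/100$. For these $w$ we output $L(w)$ with probability at least $97/100$. If $\mathcal A$ is errorless, then each run returns the wrong bit with probability at most $1/5$. In that case we output the wrong bit with probability at most $2/100$ on every $w$ in the support. This proves the first assertion for both classes.

Items~1 and~2 now have equivalent hypotheses, and by Corollary~\ref{cor:worst} they have equivalent conclusions. Finally, assume Item~3 and $\DistNP\subseteq\AvgBPP$. Theorem~\ref{thm:wa} gives $\GapMINpKT\in\prBPP$. Item~3 then gives $\MINpKT\in\prBPP$, and Corollary~\ref{cor:worst} gives $\NP\subseteq\BPP$.
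\end{proof}

\end{document}
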